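\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.2in]{geometry}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sph{\mathbb{S}}
\def\de{\mathrm{d}}
\def\ind{\mathbf{1}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{\bf\Large Negative Binomial scalings for Eaton's problem,\\ and a counterexample to Misiewicz's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eaton's problem asks for the functions $N$, called standards, for which some random vector $X$ has all its linear forms $\ip{x}{X}$ distributed as $N(x)Y$, for a single random variable $Y$. Equivalently, it asks when a non-constant continuous function of $N$ can be positive definite. Stable laws show that the norm of a subspace of $L_p$, with $0<p\le2$, is a standard, and Misiewicz conjectured that there are no others. In this paper we disprove the conjecture. We start from a signed measure with the required projections, and we make it positive by a random change of scale, whose logarithm contains a negative Binomial number of jumps. We show that: i) a sufficiently smooth $N$ is a standard if and only if the Fourier transform of $\log N$ is strictly negative away from the origin; ii) in every dimension $n\ge3$, which is the largest possible range, there is an explicit norm that is a standard and embeds in no $L_p$ with $0<p\le2$; iii) the conjecture also fails for an equivalent norm on the infinite-dimensional Hilbert space.
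\end{abstract}

\section{Introduction}\label{sec:intro}

The problem of describing the random vectors whose one-dimensional projections all have the same shape was posed by \citet{Eaton}, and it generalizes a question of \citet{Schoenberg} on positive definite functions. For $n\ge2$, call \emph{gauge} a continuous function $N$ on $\R^n$ that is positive away from the origin and satisfies $N(tx)=|t|N(x)$ for $t\in\R$. Norms are the convex gauges. A random vector $X$ is an \emph{$n$-dimensional version} of a random variable $Y$, with $\P(Y=0)<1$, if
\begin{equation}\label{eq:version}
\ip{x}{X}\overset{d}{=}N(x)\,Y\qquad\text{for all }x\in\R^n .
\end{equation}
The gauge $N$ is then called a \emph{standard}. In terms of characteristic functions, $N$ is a standard if and only if $f(N(\cdot))$ is positive definite for some non-constant continuous $f$. The goal is to determine all standards. The classical examples come from symmetric $p$-stable vectors \citep{Levy}. Their standards are the gauges that \emph{embed in $L_p$}, for some $0<p\le2$, i.e.
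\begin{equation}\label{eq:Lp}
N(x)^p=\int_{\Sph}|\ip{x}{u}|^p\,\mu(\de u)
\end{equation}
for a finite positive measure $\mu$ on the unit sphere $\Sph$.

Misiewicz conjectured that every standard embeds in $L_p$ for some $0<p\le2$; see \citet{Mis88,Mis96} and the account in \citet{Kol11}. The conclusion holds whenever $Y$ has a finite moment of some positive order. It also holds for all norms on $\R^2$, since they embed in $L_1$. Further support comes from the spaces $\ell_q^n$ with $n\ge3$ and $2<q\le\infty$, which embed in no such $L_p$ \citep{Kol91} and whose norms are not standards \citep{Mis89,Zast}. The strongest general result that we know of is due to \citet{Kol11}, who proved a weaker conjecture of \citet{Lis}: every standard embeds in $L_0$. This means that the Fourier transform of $\log N$ is a non-positive distribution away from the origin \citep{KKYY}. The condition is not sufficient, as every norm on $\R^3$ satisfies it. Standards thus lie somewhere between the subspaces of the spaces $L_p$ and those of $L_0$ and, to the best of our knowledge, Misiewicz's conjecture has remained open.

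\subsection{Our contributions}

Our approach to Eaton's problem has a parallel in Bayesian nonparametrics. \citet{CFMB}, building on the scaled processes of \citet{JOT}, treat the law of the scale of a stable completely random measure as a free parameter. They choose this law so that a Poisson intensity is multiplied by a Gamma variable, and Poisson counts become negative Binomial. Our construction resembles both steps, and borrows their Gamma--Poisson form of the negative Binomial law, for a different purpose. A random change of scale preserves \eqref{eq:version}, and it does so even when the law of $X$ is a \emph{signed} measure. We show that the law of the scale can be chosen so as to remove the negative part of that measure. Gamma mixing provides the right law: under negative Binomial weights, one more jump in the logarithm of the scale costs only a bounded factor.

This leads to three results. First, we solve Eaton's problem for gauges with $n-1$ Dini continuous derivatives: such a gauge is a standard if and only if the Fourier transform of $\log N$ is \emph{strictly} negative away from the origin. Second, we exhibit norms on $\R^n$, for every $n\ge3$, that pass this test and embed in no $L_p$ with $0<p\le2$. This disproves Misiewicz's conjecture. The norms are arbitrarily close to the Euclidean one, and in a natural Banach space of gauges the generic standard is a counterexample. Third, we solve the analogous question for positive random vectors, and we deduce a counterexample that is isomorphic to the infinite-dimensional Hilbert space.

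\subsection{Organization of the paper}

Section \ref{sec:scaling} introduces signed versions and their negative Binomial scalings. Section \ref{sec:main} applies them to Eaton's problem, and states the characterization and the counterexamples. Section \ref{sec:ill} illustrates the results in dimension three and for generic gauges, and Section \ref{sec:disc} discusses what is left open. All proofs are deferred to the Appendix.

\section{Random scalings for multidimensional versions}\label{sec:scaling}

We write $|x|$ for the Euclidean norm, $\de u$ for the surface measure on $\Sph$, and $\widehat F(\xi)=\int F(x)e^{-i\ip{x}{\xi}}\de x$. Densities are identified with the measures they define. For finite signed measures $G$ on $\R$ and $Q$ on $\R^n$, the \emph{scaling} $G\circ Q$ is the image of $G\otimes Q$ under $(w,\xi)\mapsto e^w\xi$. Thus $G$ plays the role of the law of the logarithm of the scale, and $G'\circ(G\circ Q)=(G'*G)\circ Q$. If the Fourier transform of $Q$ is $f(N(x))$, then that of $G\circ Q$ is $\int f(e^wN(x))G(\de w)$, which is again a function of $N(x)$.

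\subsection{Scalings of stable versions}

We first recall the classical link between versions and $L_p$ spaces \citep[see][]{Mis96,Kol05}.

\begin{proposition}\label{prop:classical}
Let $N$ be a gauge and $0<p\le2$. Then: i) if $N$ embeds in $L_p$, then $\exp\{-N^p\}$ is the characteristic function of a symmetric $p$-stable vector; ii) if \eqref{eq:version} holds and $\E|Y|^p<\infty$, then $N$ embeds in $L_p$; iii) if $N$ embeds in $L_p$, then it embeds in $L_r$ for all $0<r<p$.
\end{proposition}

Part i) is L\'evy's theorem, part ii) follows by taking $p$-th moments in \eqref{eq:version}, and part iii) combines the two. Scaling a stable vector changes the law of $Y$ but not the standard. New standards therefore require a different starting point.

\subsection{Signed versions}

We say that a gauge is \emph{regular} if it is of class $C^{n-1}$ away from the origin, and its derivatives of order $n-1$ have, on $\{1\le|x|\le2\}$, a modulus of continuity $\omega$ that satisfies Dini's condition $\int_0^1\omega(s)s^{-1}\de s<\infty$. Every gauge of class $C^n$ away from the origin is regular. Fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
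\begin{equation}\label{eq:profiles}
q=(2\pi)^{-n}\,\widehat{\chi(N)},\qquad \nu_u(t)=e^{nt}q(e^tu),\qquad u\in\Sph,\ t\in\R .
\end{equation}
The function $q$ is real, even and continuous. In the coordinates $\xi=e^tu$ we have $q(\xi)\de\xi=\nu_u(t)\,\de t\,\de u$, and we call $\nu_u$ the \emph{profile} of $q$ along the ray $u$.

\begin{proposition}\label{prop:signed}
Let $N$ be a regular gauge. Then:
\begin{itemize}
\item[i)] there is a bounded integrable function $\kappa$ on $\R$ such that $|\nu_u|\le\kappa$ for all $u\in\Sph$;
\item[ii)] the function $m_N(u)=\int_\R\nu_u(t)\de t$ is continuous on $\Sph$ and, as distributions on $\R^n\setminus\{0\}$,
\begin{equation}\label{eq:m}
\widehat{\log N}(\xi)=-(2\pi)^n|\xi|^{-n}\,m_N(\xi/|\xi|).
\end{equation}
\end{itemize}
\end{proposition}

The proof is in Appendix \ref{app:scaling}. By part i), $q$ is integrable. It is therefore a signed density of total mass one, with Fourier transform $\chi(N)$: it has every property required of a version, except positivity. By part ii), the mass $m_N(u)$ that it puts on each ray does not depend on $\chi$, and $N$ embeds in $L_0$ exactly when $m_N\ge0$. The profiles of $G\circ q$ are the convolutions $\nu_u*G$. A scaling thus moves mass along each ray, and never from one ray to another.

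\subsection{Negative Binomial scalings}

We now choose the law of the scale. Fix $c\ge0$, let $\Lambda$ be a Gamma variable with shape $c+1$ and rate $1$, and let $K$ be Poisson with mean $\Lambda$, given $\Lambda$. As in \citet{CFMB}, $K$ is negative Binomial, and
\begin{equation}\label{eq:NB}
\pi_j=\P(K=j)=\frac{\Gamma(c+1+j)}{\Gamma(c+1)\,j!}\,2^{-c-1-j},\qquad \frac{\pi_j}{\pi_{j+1}}=\frac{2(j+1)}{c+1+j}\le2 .
\end{equation}
For $\delta>0$ and a probability density $\rho$ on $\R$, let $e_\delta(t)=\frac\delta2e^{-\delta|t|}$ and
\begin{equation}\label{eq:g}
g=\sum_{j\ge0}\pi_j\;e_\delta*\rho^{*j}.
\end{equation}
This is the density of a Laplace variable plus $K$ independent jumps with density $\rho$.

\begin{proposition}\label{prop:NB}
Let $\mathcal V$ be a family of real measurable functions on $\R$. Suppose that $|\nu|\le\kappa$ and $\int\nu\ge m_0$ for all $\nu\in\mathcal V$, where $\kappa$ is integrable and $m_0>0$. Then $\delta$ and $\rho$ can be chosen so that the density \eqref{eq:g} satisfies
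\[
(\nu*g)(t)\ge\frac{m_0}{2}\,g(t)>0\qquad\text{for all }t\in\R\text{ and }\nu\in\mathcal V .
\]
\end{proposition}

The proof is in Appendix \ref{app:scaling}. The Laplace factor averages out the central part of $\nu$, and the jumps absorb its tails, however slowly $\kappa$ decays. The second step rests on the bound in \eqref{eq:NB}, which fails for Poisson weights. Series of this kind are familiar from the iteration of \citet{Rubio}, and the use of a convolution to produce positivity is reminiscent of the theorem of \citet{Polya} on positive polynomials.

\section{Negative Binomial scalings for Eaton's problem}\label{sec:main}

\subsection{A characterization of regular standards}

Propositions \ref{prop:signed} and \ref{prop:NB} produce a version as soon as every ray has positive mass. The next theorem shows that this condition is also necessary.

\begin{theorem}\label{thm:char}
A regular gauge $N$ on $\R^n$, $n\ge2$, is a standard if and only if $m_N(u)>0$ for every $u\in\Sph$. In that case, $N$ is the standard of a version with a strictly positive density.
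\end{theorem}

Theorem \ref{thm:char} is proved in Appendix \ref{app:eaton}. For regular gauges, it sharpens the necessary condition $m_N\ge0$ of \citet{Kol11} into a necessary and sufficient one. A single zero of $m_N$ rules out every non-constant continuous positive definite function of $N$.

\subsection{A counterexample to Misiewicz's conjecture}

Write $x=(x',x_n)\in\R^{n-1}\times\R$. Let $h$ be a smooth function on $(0,\infty)$ that vanishes on $[1,\infty)$ and satisfies
\[
h(t)=t^{n-1}\,\frac{\cos(\log t)}{(\log t)^2}\qquad\text{for }0<t\le1/e .
\]
Put $h(0)=h(\infty)=0$, and define
\begin{equation}\label{eq:example}
N_\eps(x)=|x|\exp\big\{\eps\,h(|x_n|/|x'|)\big\}.
\end{equation}

\begin{theorem}\label{thm:counter}
Let $n\ge2$, and let $\eps>0$ be sufficiently small. Then: i) $N_\eps$ is a standard; ii) $N_\eps$ embeds in no $L_p$ with $0<p\le2$; iii) if $n\ge3$, then $N_\eps$ is a norm.
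\end{theorem}

Theorem \ref{thm:counter} is proved in Appendix \ref{app:eaton}. The conjecture thus fails for gauges in every dimension $n\ge2$, and for norms in every dimension $n\ge3$. By Proposition \ref{prop:classical}, every version with standard $N_\eps$ has $\E|Y|^p=\infty$ for all $p>0$, and none is a scaling of a stable vector. The example is suggested by a count of derivatives. Recovering $\mu$ from \eqref{eq:Lp} takes $n-1+p$ derivatives across the equator $x_n=0$, whereas recovering $m_N$ takes $n-1$. The function $h$ has $n-1$ derivatives and only a logarithm to spare.

\subsection{Positive vectors and infinite dimensions}

Let $(S_1,S_2)$ be the masses that a $\sigma$-stable completely random measure gives to two disjoint sets of equal base measure, multiplied by a common independent random scale. Then $aS_1+bS_2$ has the law of $(a^\sigma+b^\sigma)^{1/\sigma}S_1$ for all $a,b\ge0$. More generally, scalings of positive $\beta$-stable vectors satisfy $aS_1+bS_2\overset d=\Psi(a,b)S$ for some variable $S$, where
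\begin{equation}\label{eq:posstable}
\Psi(a,b)^\beta=\int_{[0,1]}\{aw+b(1-w)\}^\beta\,\mu(\de w)
\end{equation}
and $\mu$ is a finite positive measure. To go beyond these examples, fix $\sigma\in(1/2,1)$ and set
\[
H(z)=\frac{z(1-z)^2}{(1-\log z)^2},\qquad
\Psi_\eps(a,b)=(a^\sigma+b^\sigma)^{1/\sigma}\exp\Big\{\eps H\Big(\frac{a+b}{(\sqrt a+\sqrt b)^2}\Big)\Big\},
\]
with $\Psi_\eps(0,0)=0$.

\begin{theorem}\label{thm:inf}
Let $\eps>0$ be sufficiently small. Then:
\begin{itemize}
\item[i)] there are positive random variables $S_1,S_2,S$ with $aS_1+bS_2\overset d=\Psi_\eps(a,b)S$ for all $a,b\ge0$;
\item[ii)] $\Psi_\eps$ has no representation \eqref{eq:posstable} with $\beta\in(0,1)$;
\item[iii)] $\|(y,z)\|=\Psi_\eps(|y|^2,|z|^2)^{1/2}$ is an equivalent norm on the Hilbert space $\ell_2\oplus\ell_2$. A non-constant continuous function of this norm is positive definite, but the space is not linearly isometric to a subspace of any $L_p$ with $0<p\le2$.
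\end{itemize}
\end{theorem}

Theorem \ref{thm:inf} is proved in Appendix \ref{app:inf}. The scaling is again that of Proposition \ref{prop:NB}, while the signed version comes from a Laplace inversion instead of a Fourier inversion.

\section{Illustrations}\label{sec:ill}

\subsection{Norms in dimension three}

For a gauge on $\R^3$, let $A_u(s)$ be the area of the section $\{x:N(x)\le1,\ \ip{x}{u}=s\}$.

\begin{corollary}\label{cor:three}
A regular gauge on $\R^3$ is a standard if and only if $A_u''(0)<0$ for every $u\in\Sph$.
\end{corollary}

For a norm, the central section is the largest one, so that $A_u''(0)\le0$. The only obstruction is then a direction in which the area of the sections is flat to second order. For instance, the norm of $\ell_q^3$ with $2<q<\infty$ is regular, and along a coordinate axis $A_u(s)$ is proportional to $(1-|s|^q)^{2/q}$. This recovers the theorem of \citet{Zast} for these spaces.

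\subsection{Generic standards}

Let $\mathcal B$ be the space of even functions on $\R^n\setminus\{0\}$ that are homogeneous of degree zero and of class $C^{n-1}$, and whose derivatives of order $n-1$ have modulus of continuity $O(\log^{-2}(1/s))$ on $\{1\le|x|\le2\}$. With its natural rotation invariant norm, $\mathcal B$ is a Banach algebra. Each $v\in\mathcal B$ defines a regular gauge $|x|e^{v(x)}$.

\begin{corollary}\label{cor:generic}
The set of $v\in\mathcal B$ for which $|x|e^{v(x)}$ is a standard is open and non-empty. The set of $v\in\mathcal B$ for which it embeds in some $L_p$, $0<p\le2$, is meagre.
\end{corollary}

Both corollaries are proved in Appendix \ref{app:eaton}.

\section{Discussion}\label{sec:disc}

\citet{CFMB} randomized the scale of a stable random measure to obtain a richer posterior distribution. We have shown that a similar operation, applied to a signed measure, creates probability laws whose standards no stable law can have. Standards form a class strictly larger than that of the subspaces of the spaces $L_p$, $0<p\le2$, both in finite and in infinite dimensions. In particular, the moment assumption in Proposition \ref{prop:classical} cannot be dropped.

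Theorem \ref{thm:counter} settles Misiewicz's conjecture, but Theorem \ref{thm:char} solves Eaton's problem only for regular gauges. For a general gauge, $m_N$ is a distribution and the profiles need not have a common integrable bound, and we do not have a characterization. A second question concerns the tails of $Y$. Our proof ties them to the modulus of continuity of the top derivatives of $N$, and it would be of interest to find the lightest tails that a given standard allows.

\appendix

\section{A brief account on Laplace transforms}\label{app:laplace}

Besides Proposition \ref{prop:classical} and the uniqueness theorems for Fourier and Laplace transforms, we use two classical facts. Throughout the appendices, $C$ is a positive constant that may change from line to line.

\begin{itemize}
\item[(L1)] Let $L(z)=\int_\R e^{zt}\lambda(\de t)$, with $\lambda$ a positive measure, and let $(z_-,z_+)$ be the interior of the set of real $z$ where $L$ is finite, assumed non-empty. Then $L$ is holomorphic on $z_-<\Re z<z_+$. If $z_+<\infty$, then $L$ has no holomorphic continuation to a neighbourhood of $z_+$. This is Landau's theorem \citep[Chapter II, Section 5]{Widder}.
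\item[(L2)] A function that is holomorphic on an open strip, and extends continuously with value zero to a segment of its boundary, vanishes identically. This follows from Schwarz's reflection principle.
\end{itemize}

\section{Signed versions and their scalings: proofs and details}\label{app:scaling}

\subsection{Proof of Proposition \ref{prop:signed}}

We study $q$ through integrals over hyperplanes, as is usual in the Fourier analysis of convex bodies \citep{GKS,Kol05}. Put $\chi_0=\chi$, $\chi_{j+1}(r)=r\chi_j'(r)$ and $F_j=\chi_j(N)$. The functions $F_0,F_1,F_2$ are constant near the origin, are of class $C^{n-1}$, and are supported in an open ball of some radius $s_0>1$. Their derivatives of order $n-1$ have a common non-decreasing modulus of continuity that satisfies Dini's condition, which we again call $\omega$. For $u\in\Sph$, let
\[
R_j(s)=\int_{u^\perp}F_j(su+y)\,\de y,\qquad B_j=R_j^{(n-1)} .
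\]
Each $B_j$ is supported in $(-s_0,s_0)$ and has modulus of continuity $C\omega$. Here and below, constants do not depend on $u$.

Homogeneity of $N$ gives $\ip{x}{\nabla F_j(x)}=F_{j+1}(x)$. Integrating over the hyperplane $su+u^\perp$, and integrating by parts in $y$, we get
\[
sR_j'(s)-(n-1)R_j(s)=R_{j+1}(s),\qquad j=0,1 .
\]
Hence $R_0$ and $R_1$ are of class $C^n$ for $s\ne0$, and $n-1$ differentiations give $sB_j'(s)=B_{j+1}(s)$ there. Since $B_j$ is bounded and $B_{j+1}$ is continuous, this forces $B_{j+1}(0)=0$. So $|B_1(s)|+|B_2(s)|\le C\omega(|s|)$. As $B_0'=B_1/s$ and $B_0''=(B_2-B_1)/s^2$, we obtain
\begin{equation}\label{eq:B}
|B_0(s)-B_0(0)|+|sB_0'(s)|+|s^2B_0''(s)|\le C\omega(|s|),\qquad s\neq0 .
\end{equation}
By Dini's condition $B_0'$ is integrable, and so $B_0$ is absolutely continuous.

Since $\widehat F_0(ru)=\int R_0(s)e^{-irs}\de s$, we have $r^n|\widehat F_0(ru)|=|\int B_0'(s)e^{-irs}\de s|$ for $r>0$. Let $r\ge1$. On $|s|\le1/r$, integrate by parts using the primitive $B_0-B_0(0)$ of $B_0'$. On $|s|>1/r$, integrate by parts using a primitive of $e^{-irs}$. By \eqref{eq:B},
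\[
r^n|\widehat F_0(ru)|\le C\omega(1/r)+\frac Cr\int_{1/r}^{s_0}\frac{\omega(s)}{s^2}\,\de s .
\]
The right-hand side is bounded. By Fubini's theorem, its integral over $(1,\infty)$ against $\de r/r$ is at most $C\int_0^{s_0}\omega(s)s^{-1}\de s<\infty$. With $r=e^t$, this provides $\kappa(t)$ for $t\ge0$. For $t<0$ we take $\kappa(t)=Ce^{nt}$, because $q$ is bounded. This proves i).

Continuity of $m_N$ follows by dominated convergence. Let $\varphi$ be smooth with compact support in $\R^n\setminus\{0\}$, so that $\int\widehat\varphi=0$. For $a>0$,
\[
\int\chi(aN(x))\,\widehat\varphi(x)\,\de x=(2\pi)^n\int|\xi|^{-n}\,\nu_{\xi/|\xi|}(\log|\xi|-\log a)\,\varphi(\xi)\,\de\xi .
\]
Integrate over $a\in(\eta,\infty)$ against $\de a/a$, and let $\eta\downarrow0$. By i), the right-hand side tends to $(2\pi)^n\int|\xi|^{-n}m_N(\xi/|\xi|)\varphi(\xi)\de\xi$. With $I(y)=\int_y^\infty\chi(a)\de a/a$, the left-hand side equals
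\[
\int\{I(\eta N(x))-I(\eta)\}\,\widehat\varphi(x)\,\de x .
\]
The term in braces tends to $-\log N(x)$, and it is bounded in absolute value by $|\log N(x)|$. Dominated convergence yields \eqref{eq:m}. \qed

\subsection{Proof of Proposition \ref{prop:NB}}

We may assume $\kappa>0$. Choose $T>0$ such that $\eta=\int_{|s|>T}\kappa(s)\de s\le m_0/8$, and then $\delta$ such that $(e^{\delta T}-1)\int\kappa\le m_0/8$. Let $\rho(s)=\kappa(s)\ind(|s|>T)/\eta$. The density $g$ inherits from $e_\delta$ the bound
\[
|g(t-s)-g(t)|\le(e^{\delta|s|}-1)\,g(t).
\]
Moreover, by \eqref{eq:NB},
\[
\rho*g=\sum_{j\ge0}\pi_j\,e_\delta*\rho^{*(j+1)}\le2\sum_{j\ge0}\pi_{j+1}\,e_\delta*\rho^{*(j+1)}\le2g .
\]
Therefore, for $\nu\in\mathcal V$ and $t\in\R$,
\begin{align*}
(\nu*g)(t)&\ge g(t)\int_{-T}^T\nu(s)\de s-\int_{-T}^T\kappa(s)|g(t-s)-g(t)|\de s-\eta\,(\rho*g)(t)\\
&\ge\Big(m_0-\eta-\frac{m_0}8-2\eta\Big)g(t)\ge\frac{m_0}2\,g(t).
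\end{align*}
\qed

\section{Eaton's problem in finite dimensions: proofs}\label{app:eaton}

\subsection{Proof of Theorem \ref{thm:char}}

Suppose that $m_N>0$. By continuity, $\min_\Sph m_N>0$. Propositions \ref{prop:signed} and \ref{prop:NB} give a probability density $g$ with $\nu_u*g>0$ for all $u$. Then $g\circ q$ is a probability measure with a strictly positive density. Its characteristic function is $f(N(x))$, where $f(r)=\int\chi(e^wr)g(w)\de w$. Since $f(0)=1$ and $f(r)\to0$ as $r\to\infty$, the gauge $N$ is a standard.

Conversely, suppose that \eqref{eq:version} holds. For almost every $x$ we have $\P(\ip{x}{X}=0,X\ne0)=0$, and hence $\P(X=0)=\P(Y=0)$. Conditioning $X$ and $Y$ to be non-zero preserves \eqref{eq:version}, so we may assume that $Y\ne0$ almost surely. Let $P_X$ be the law of $X$, let $G$ be the law of $\log|Y|$, and let $f(|t|)$ be the characteristic function of $Y$, which is symmetric by \eqref{eq:version}.

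Let $\rho_0$ be the even Schwartz function on $\R$ with Fourier transform $\chi(|t|)$. Put $g_0(w)=2e^w\rho_0(e^w)$, which is integrable and has integral $1$. By Fubini's theorem,
\[
\E\,\chi(|Y|N(x))=\int_\R\rho_0(y)f(|y|N(x))\,\de y=\int_\R g_0(w)f(e^wN(x))\,\de w .
\]
The two ends of this identity are the Fourier transforms of $G\circ q$ and of $g_0\circ P_X$, so these measures coincide. Proposition \ref{prop:NB}, applied to the single function $g_0$, gives a probability density $g$ with $g*g_0\ge0$. The probability density $g_1=g*G$ then satisfies
\[
g_1\circ q=(g*g_0)\circ P_X\ge0 .
\]
So $(\nu_u*g_1)(t)\ge0$ for almost every $(u,t)$. This function is jointly continuous, because $\nu_u(t)$ is bounded and jointly continuous. The inequality therefore holds for every $(u,t)$.

Assume that $m_N(u)\le0$ for some $u$. The non-negative function $\nu_u*g_1$ has integral $m_N(u)$, so it vanishes identically. As $\widehat g_1$ has no zero near the origin, the function
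\[
\Theta(z)=\int_\R e^{zt}\nu_u(t)\,\de t
\]
vanishes on a segment of the imaginary axis. Since $\nu_u$ is integrable and $|\nu_u(t)|\le Ce^{nt}$, the function $\Theta$ is continuous on $-n<\Re z\le0$ and holomorphic in the interior. By (L2), $\Theta\equiv0$. On the other hand, Fourier inversion on the line gives
\[
\Theta(1-n)=\int_0^\infty q(ru)\,\de r=\frac{\pi}{(2\pi)^n}\int_{u^\perp}\chi(N(y))\,\de y>0 ,
\]
which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:counter}}

\emph{Proof of i) and iii).} As $t\downarrow0$ we have $h^{(j)}(t)=O(t^{n-1-j}\log^{-2}(1/t))$ for $0\le j\le n$. Hence $t\mapsto h(|t|)$ is of class $C^{n-1}$ on $\R$. Consider its derivative of order $n-1$ at two points at a small distance $s$. The two values differ by $O(\log^{-2}(1/s))$ if both points lie in $[-2\sqrt s,2\sqrt s]$, and by $O(\sqrt s)$ otherwise, by the mean value theorem. Since $h$ vanishes on $[1,\infty)$, the function $h(|x_n|/|x'|)$ belongs to $\mathcal B$, and $N_\eps$ is regular for every $\eps$.

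By \eqref{eq:m}, $m_{N_\eps}=(1-\eps)m_{N_0}+\eps m_{N_1}$. The function $m_{N_0}$ is rotation invariant and has integral $\int q=1$, so it is a positive constant. The function $m_{N_1}$ is bounded. Thus $m_{N_\eps}>0$ for small $\eps$, and i) follows from Theorem \ref{thm:char}.

If $n\ge3$, then $N_\eps^2$ is of class $C^2$ away from the origin. Its Hessian is homogeneous of degree zero, and it tends uniformly to twice the identity as $\eps\to0$. So, for small $\eps$, the function $N_\eps^2$ is convex and $N_\eps$ is a norm.

\medskip
\emph{Proof of ii).} Suppose that $N_\eps$ satisfies \eqref{eq:Lp}. By Proposition \ref{prop:classical} we may assume $0<p<1$. Let $(Z',Z_n)$ be a standard Gaussian vector in $\R^n$, and $c_p=\E|Z_n|^p$. For $s>0$,
\begin{equation}\label{eq:gauss}
\E\big[N_\eps(Z',sZ_n)^p-|Z'|^p\big]=c_p\int_\Sph\big\{(|u'|^2+s^2u_n^2)^{p/2}-|u'|^p\big\}\mu(\de u).
\end{equation}
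Put $\psi(t)=(1+t^2)^{p/2}e^{p\eps h(t)}$, so that $N_\eps(x)^p=|x'|^p\psi(|x_n|/|x'|)$. For $p<\Re z<1$, define
\begin{align*}
M(z)&=\int_0^\infty\{\psi(t)-1\}\,t^{-z-1}\de t,\\
M_0(z)&=\int_0^\infty\{(1+t^2)^{p/2}-1\}\,t^{-z-1}\de t=\frac{\Gamma(-z/2)\,\Gamma((z-p)/2)}{2\,\Gamma(-p/2)},\\
E(z)&=c_p^{-1}\,\E|Z'|^{p-z}\,\E|Z_n|^z=C\,\Gamma\Big(\frac{n-1+p-z}2\Big)\Gamma\Big(\frac{1+z}2\Big).
\end{align*}
All these integrals converge absolutely. The formulas show that $1/M_0$ is entire and has only real zeros, and that $E$ is holomorphic and zero-free on the strip $\Sigma=\{p<\Re z<n-1+p\}$.

Multiply \eqref{eq:gauss} by $s^{-z-1}$ and integrate over $s>0$. The left-hand side gives $c_pE(z)M(z)$. For real $z\in(p,1)$, Tonelli's theorem applied to the right-hand side shows that $\mu\{u'=0\}=0$ and that
\[
L(z)=\int_{\{u_n\ne0\}}|u'|^p\,\big(|u_n|/|u'|\big)^z\,\mu(\de u)
\]
is finite. Fubini's theorem then gives $L(z)M_0(z)=E(z)M(z)$ for $p<\Re z<1$. Note that $L$ is the Laplace transform of a positive measure, as in (L1).

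Next, write $\psi(t)=(1+t^2)^{p/2}+p\eps h(t)\ind(t\le1/e)+r(t)$. The remainder $r$ is bounded and vanishes for $t\ge1$. At the origin it is $O(t^{n+1}+t^{2n-2})$, and hence $O(t^n)$. So $P(z)=\int_0^1r(t)t^{-z-1}\de t$ is holomorphic on $\Re z<n$, which contains $\Sigma$. We obtain
\begin{equation}\label{eq:L}
L(z)=E(z)\Big\{1+\frac{p\eps J(z)+P(z)}{M_0(z)}\Big\},\qquad J(z)=\int_1^\infty e^{-(n-1-z)y}\,\frac{\cos y}{y^2}\,\de y,
\end{equation}
for $p<\Re z<1$. The function $J$ is holomorphic on $\Re z<n-1$, where
\begin{equation}\label{eq:J}
J''(z)=\frac12\Big\{\frac{e^{-(n-1-z+i)}}{n-1-z+i}+\frac{e^{-(n-1-z-i)}}{n-1-z-i}\Big\}.
\end{equation}
Thus $J$ continues holomorphically to the horizontal strip $|\Im z|<1$. The right-hand side of \eqref{eq:L} is then holomorphic on $\Sigma\cap\{|\Im z|<1\}$, which contains the real segment $(p,n-1+p)$. By (L1), the integral $L$ converges on this whole segment, and it is holomorphic on all of $\Sigma$.

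By the identity theorem, $p\eps J=M_0\,(L/E-1)-P$ on $\{p<\Re z<n-1,\ \Im z>0\}$. The right-hand side is holomorphic near the point $n-1+i$ of $\Sigma$. But, by \eqref{eq:J}, $J''$ is unbounded near that point. This contradiction proves ii). \qed

\subsection{Proof of Corollary \ref{cor:three}}

In the notation of Appendix \ref{app:scaling}, $R_0(s)=-\int_1^2\chi'(a)\,a^2A_u(s/a)\,\de a$. By the implicit function theorem $A_u$ is of class $C^2$ near $0$, so $R_0''(0)=A_u''(0)$. Fourier inversion gives
\[
m_N(u)=\frac1{2(2\pi)^3}\int_\R r^2\,\widehat F_0(ru)\,\de r=-\frac{A_u''(0)}{8\pi^2},
\]
a known type of formula \citep{GKS,KKYY}. It remains to apply Theorem \ref{thm:char}. \qed

\subsection{Proof of Corollary \ref{cor:generic}}

Let $N=|x|e^{v}$. By \eqref{eq:m}, the map $v\mapsto m_N$ from $\mathcal B$ to $C(\Sph)$ is affine and has a closed graph, so it is continuous. The first claim follows from Theorem \ref{thm:char}.

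For $0<p\le2$, let $\mathcal C_p$ be the set of $v\in\mathcal B$ such that $|x|^pv(x)$ has the form of the right-hand side of \eqref{eq:Lp}. This is a rotation invariant convex cone. It is closed in $\mathcal B$ even for uniform convergence, because the mass of $\mu$ is proportional to $\int_\Sph v$. Suppose that $\mathcal C_p$ contains a ball with centre $v_0$. Averaging over rotations, it contains a ball centred at the constant $\bar v$ equal to the mean of $v_0$, and necessarily $\bar v>0$. Then $\bar v\exp\{p\eps h(|x_n|/|x'|)\}$ belongs to $\mathcal C_p$ for small $\eps$, contradicting Theorem \ref{thm:counter}. So $\mathcal C_p$ is nowhere dense. The map $v\mapsto e^{pv}$ is a homeomorphism of $\mathcal B$ onto an open subset of $\mathcal B$, and hence the preimage of $\mathcal C_p$ is nowhere dense too. By Proposition \ref{prop:classical}, it is enough to take the union over $p=1,1/2,1/3,\ldots$ \qed

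\section{Infinite-dimensional extension}\label{app:inf}

\subsection{Preparatory lemmas}

We write $\Psi=\Psi_\eps$. For $a\in\C\setminus(-\infty,0]$, with principal branches,
\[
z(a)=\frac{1+a}{(1+\sqrt a)^2}=\frac12+\frac12\Big(\frac{1-\sqrt a}{1+\sqrt a}\Big)^2
\]
lies in the disc $|z-1/2|<1/2$. The function $H$ is holomorphic on this disc, and $H$ and $H'$ are continuous on its closure, with $H(0)=H(1)=0$. Hence
\[
\ell(a)=\log\Psi(a,1)=\sigma^{-1}\log(1+a^\sigma)+\eps H(z(a))
\]
is holomorphic on the slit plane and continuous up to each side of the cut. Its imaginary part is bounded, and $\Re\ell(a)=\log(1+|a|)+O(1)$. Its boundary value at $-y$ from above is
\[
\lambda(y)=\sigma^{-1}\log(1+y^\sigma e^{i\pi\sigma})+\eps H(z_y),\qquad z_y=\frac{1-y}{(1+i\sqrt y)^2},\qquad y\ge0,
\]
and from below it is $\overline{\lambda(y)}$. Note that $\lambda(0)=0$ and $\Im\lambda(1)=\pi/2$.

\begin{lemma}\label{lem:lambda}
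Let $\eps>0$ be sufficiently small. The function $\lambda$ is of class $C^1$ on $(0,\infty)$ and smooth on $(0,1)$, and $|\lambda'(y)|\le C\min\{y^{\sigma-1},y^{-1}\}$. For $0<y<1$,
\begin{equation}\label{eq:lam}
\Im\lambda'(y)\ge\frac{\sin\pi\sigma}8\,y^{\sigma-1},\qquad |\lambda''(y)|\le Cy^{\sigma-2}+\frac C{(1-y)\log^3(e/(1-y))}.
\end{equation}
Moreover, $\lambda''(y)\sim-i\eps\,(1-y)^{-1}\log^{-3}(1/(1-y))$ as $y\uparrow1$.
\end{lemma}

\begin{proof}
The first term of $\lambda$ has derivative $y^{\sigma-1}e^{i\pi\sigma}/(1+y^\sigma e^{i\pi\sigma})$. On $(0,1)$, the imaginary part of this derivative is at least $y^{\sigma-1}\sin(\pi\sigma)/4$, and the second derivative is $O(y^{\sigma-2})$.

For the second term, on $(0,1)$ we have $1-z_y=O(y^{1/2})$, $z_y'=O(y^{-1/2})$ and $z_y''=O(y^{-3/2})$. Also $H'(z)=O(|1-z|)$ on the closed disc. So $H(z_y)$ has a bounded derivative on $(0,1)$, and its second derivative is $O(1/y)$ near $0$. As $y\uparrow1$ we have $z_y\sim-i(1-y)/2$ and $z_y'\to i/2$, while $H''(z)\sim2z^{-1}\log^{-3}(1/|z|)$ as $z\to0$. These estimates give all the claims on $(0,1)$. The bound on $\lambda'$ for $y\ge1$ follows from the symmetry of $\Psi$, which gives $\lambda(y)=\log y+i\pi+\overline{\lambda(1/y)}$.
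\end{proof}

Let $\phi(w)=(2\pi)^{-1/2}e^{-w^2/2}$ for $w\in\C$, and let $Z$ be a standard Gaussian variable. For $x>0$ and $t\in\R$, define
\begin{equation}\label{eq:nux}
\nu_x(t)=\frac1\pi\Im\int_0^x\lambda'(y)\,\phi'\big(t+\log(x-y)-\lambda(y)\big)\frac{\de y}{x-y}.
\end{equation}
Let $Q$ be the image of $\nu_x(t)\,\de t\,\de x$ under $(t,x)\mapsto(s_1,s_2)=(e^t,xe^t)$. The next lemma shows that $Q$ is a signed version. Its proof adapts the inversion formula of \citet{CR} for means of Dirichlet processes.

\begin{lemma}\label{lem:Q}
For $a,b>0$, the integral $\int e^{-as_1-bs_2}Q(\de s)$ converges absolutely and equals $\E\exp\{-\Psi(a,b)e^Z\}$.
\end{lemma}

\begin{proof}
Let $\Re\theta=1/2$, and put $D_\theta(y)=\{e^{-\theta\overline{\lambda(y)}}-e^{-\theta\lambda(y)}\}/(2\pi i)$. Then $D_\theta(0)=0$ and, by Lemma \ref{lem:lambda},
\[
|D_\theta(y)|+|yD_\theta'(y)|\le Ce^{C|\theta|}\min\{1,y^{-1/2}\}.
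\]
Since $e^{-\theta\ell(a)}=O((1+|a|)^{-1/2})$, Cauchy's formula on the slit plane gives $e^{-\theta\ell(a)}=\int_0^\infty D_\theta(y)(a+y)^{-1}\de y$ for $a>0$. Define
\[
T_\theta(x)=\int_0^x(x-y)^{\theta-1}D_\theta(y)\,\de y=x^\theta\int_0^1(1-v)^{\theta-1}D_\theta(xv)\,\de v .
\]
The second expression yields
\begin{equation}\label{eq:T}
|T_\theta(x)|+|xT_\theta'(x)|\le Ce^{C|\theta|}\min\{x^{1/2},1\},
\end{equation}
and the first yields $T_\theta'(x)=\int_0^x(x-y)^{\theta-1}D_\theta'(y)\de y$. We use the identity $\theta\int_y^\infty(x-y)^{\theta-1}(a+x)^{-\theta-1}\de x=(a+y)^{-1}$, Fubini's theorem and an integration by parts, to get
\[
e^{-\theta\ell(a)}=\theta\int_0^\infty T_\theta(x)(a+x)^{-\theta-1}\de x=\int_0^\infty T_\theta'(x)(a+x)^{-\theta}\de x .
\]
By the homogeneity of $\Psi$ and Euler's integral, it follows that
\[
\Gamma(\theta)\Psi(a,b)^{-\theta}=\int_0^\infty\!\!\int_\R\exp\{-e^t(a+bx)\}\,e^{\theta t}\,T_\theta'(x)\,\de t\,\de x .
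\]
Multiply by $e^{\theta^2/2}/(2\pi i)$ and integrate along the line $\Re\theta=1/2$. The resulting triple integral converges absolutely, by \eqref{eq:T}. Since $e^{\theta^2/2}=\E e^{-\theta Z}$, Mellin inversion turns the left-hand side into $\E\exp\{-\Psi(a,b)e^Z\}$. On the right-hand side we use
\[
D_\theta'=\frac{\theta}{2\pi i}\big(\lambda'e^{-\theta\lambda}-\overline{\lambda'}e^{-\theta\overline\lambda}\big),\qquad \frac1{2\pi i}\int_{\Re\theta=1/2}\theta\,e^{\theta w+\theta^2/2}\,\de\theta=\phi'(w)\quad(w\in\C).
\]
They show that $(2\pi i)^{-1}\int e^{\theta t+\theta^2/2}T_\theta'(x)\de\theta=\nu_x(t)$, which completes the proof.
\end{proof}

\begin{lemma}\label{lem:dom}
There is an integrable function $\kappa$ such that $|\nu_x(t-\log x)|\le x^{\sigma-1}\kappa(t)$ for all $0<x<1$ and $t\in\R$. Moreover, $\int_\R\nu_x(t)\de t=\Im\lambda'(x)/\pi$ for $0<x<1$.
\end{lemma}

\begin{proof}
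In \eqref{eq:nux} substitute $y=y_s=x(1-e^{-s})$. Since $\int_0^\infty\phi'(t-s-w)\de s=\phi(t-w)$, we get
\begin{equation}\label{eq:split}
\pi\,\nu_x(t-\log x)=\Im\big\{\lambda'(x)\phi(t-\lambda(x))\big\}+\Im\int_0^\infty\Delta_x(s,t-s)\,\de s,
\end{equation}
where $\Delta_x(s,w)=\lambda'(y_s)\phi'(w-\lambda(y_s))-\lambda'(x)\phi'(w-\lambda(x))$. As $\lambda$ is bounded on $(0,1)$, the first term is at most $Cx^{\sigma-1}e^{-|t|}$ in absolute value. For the same reason, for real $w$,
\[
|\Delta_x(s,w)|\le C\big\{|\lambda'(y_s)-\lambda'(x)|+x^{\sigma-1}|\lambda(y_s)-\lambda(x)|\big\}e^{-|w|}.
\]
For $s\le1$, the term in braces is at most $C(xs)^{\sigma-1}$, by the bound on $\lambda'$. For $s>1$, the interval $(y_s,x)$ lies in $(x/2,x)$ and has length $xe^{-s}$. Integrating the bounds on $\lambda'$ and $\lambda''$ over it shows that the term in braces is at most $C(x^{\sigma-1}e^{-s}+s^{-2})$. Hence
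\[
|\Delta_x(s,w)|\le Cx^{\sigma-1}\min\{s^{\sigma-1},s^{-2}\}\,e^{-|w|},
\]
which is integrable in $(s,w)$. This gives $\kappa$. Finally, $\int_\R\phi(t-w)\de t=1$ and $\int_\R\phi'(t-w)\de t=0$ for all $w\in\C$. Integrating \eqref{eq:split} in $t$ gives the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inf}}

\emph{Proof of i).} By Lemma \ref{lem:Q} and the uniqueness of Laplace transforms, $Q$ is invariant under the exchange of $s_1$ and $s_2$. By Lemma \ref{lem:dom}, it has finite variation on $\{s_2<s_1\}$, and hence on the whole open quadrant. Letting $a,b\downarrow0$ in Lemma \ref{lem:Q} shows that its total mass is $1$.

By Lemma \ref{lem:dom} and \eqref{eq:lam}, Proposition \ref{prop:NB} applies to the functions $x^{1-\sigma}\nu_x(\cdot-\log x)$, $0<x<1$. It gives a probability density $g$ with $\nu_x*g>0$ for all such $x$. The measure $g\circ Q$ is absolutely continuous, symmetric, and positive on $\{s_2<s_1\}$. It is therefore the law of a positive vector $(S_1,S_2)$. Let $W$ have density $g$ and be independent of $Z$, and put $S=e^{W+Z}$. Then Lemma \ref{lem:Q} and continuity give
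\begin{equation}\label{eq:LT}
\E\,e^{-aS_1-bS_2}=\E\,e^{-\Psi(a,b)S},\qquad a,b\ge0 .
\end{equation}
Since $\Psi$ is homogeneous of degree one, this is i).

\medskip
\emph{Proof of ii).} Suppose that \eqref{eq:posstable} holds with $\beta\in(0,1)$. Set $b=1$, continue both sides in $a$ to the slit plane, and take imaginary parts on the upper side of the cut. This gives
\[
V(y):=\Im e^{\beta\lambda(y)}=\int_{[0,\infty)}(y-x)_+^\beta\,\tilde\mu(\de x),
\]
where $\tilde\mu\ge0$ is the image of the measure $\sin(\pi\beta)w^\beta\mu(\de w)$ on $(0,1]$ under $w\mapsto(1-w)/w$. Consequently,
\[
U(y):=\int_0^y(y-x)^{-\beta}V(x)\,\de x=\Gamma(1-\beta)\Gamma(1+\beta)\int(y-x)_+\,\tilde\mu(\de x)
\]
is convex.

Now $V''=\beta\Im(\lambda''e^{\beta\lambda})+O(1)$ as $x\uparrow1$, and $\Re e^{\beta\lambda(1)}>0$ because $\beta\Im\lambda(1)=\beta\pi/2$. By Lemma \ref{lem:lambda}, there are $y_0\in(0,1)$ and $c_0>0$ such that $V''(x)\le-c_0(1-x)^{-1}\log^{-3}(1/(1-x))$ on $(y_0,1)$. For $y\in(y_0,1)$, write
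\[
U(y)=\int_0^{y_0}(y-x)^{-\beta}V(x)\de x+\int_0^{y-y_0}s^{-\beta}V(y-s)\de s
\]
and differentiate twice. As $y\uparrow1$,
\[
U''(y)=O(1)+\int_{y_0}^y(y-x)^{-\beta}V''(x)\,\de x\le O(1)-c_0\int_{y_0}^y\frac{\de x}{(1-x)^{1+\beta}\log^3(1/(1-x))}\longrightarrow-\infty .
\]
This contradicts the convexity of $U$.

\medskip
\emph{Proof of iii).} Let $\Phi(s,t)=\Psi(s^2,t^2)^{1/2}$ for $s,t\ge0$. Then $\Phi(1,t)=\Phi_0(t)e^{\eps k(t)}$, where $\Phi_0(t)=(1+t^{2\sigma})^{1/(2\sigma)}$ and $k$ is smooth on $[0,2]$, with $k(0)=k'(0)=0$. Since $1<2\sigma<2$, the function $\Phi_0''$ is bounded below on $(0,2]$ by a positive constant. The second derivative of $\Phi_0(e^{\eps k}-1)$ is $O(\eps)$, uniformly on $(0,2]$. So, for small $\eps$, $\Phi(1,\cdot)$ is convex on $[0,2]$ and has derivative zero at $0$. By homogeneity and symmetry, $\Phi$ is convex on the quadrant and non-decreasing in each argument. Hence $\|(y,z)\|=\Phi(|y|,|z|)$ is a norm, clearly equivalent to the Hilbert norm. By \eqref{eq:LT},
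\[
\E\exp\{-S\|(y,z)\|^2\}=\E\exp\{-S_1|y|^2-S_2|z|^2\}.
\]
The left-hand side is a non-constant continuous function of the norm. The right-hand side is a mixture of Gaussian kernels, and so it is positive definite.

Suppose that the space is linearly isometric to a subspace of some $L_p$ with $0<p\le2$. By Proposition \ref{prop:classical}, there is $\beta\in(0,1)$ such that every subspace $\R^d\oplus\R^d$ satisfies \eqref{eq:Lp} with exponent $2\beta$. Evaluate \eqref{eq:Lp} at $(\sqrt{a/d}\,Z_1,\sqrt{b/d}\,Z_2)$, where $Z_1$ and $Z_2$ are independent standard Gaussian vectors in $\R^d$, and take expectations. We obtain
\[
\E\,\Psi\big(a|Z_1|^2/d,\;b|Z_2|^2/d\big)^\beta=\int_{[0,1]}\{aw+b(1-w)\}^\beta\mu_d(\de w)
\]
for a finite positive measure $\mu_d$ that does not depend on $(a,b)$. As $d\to\infty$, the left-hand side tends to $\Psi(a,b)^\beta$, by the law of large numbers and the bound $\Psi(a,b)\le C(a+b)$. Taking $a=b=1$ shows that the masses of the $\mu_d$ are bounded. Any weak limit point of $(\mu_d)$ then satisfies \eqref{eq:posstable}, which contradicts ii). \qed

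\begin{thebibliography}{99}

\bibitem[Camerlenghi et~al.(2021)]{CFMB}
F.~Camerlenghi, S.~Favaro, L.~Masoero and T.~Broderick. Scaled process priors for Bayesian nonparametric estimation of the unseen genetic variation. arXiv:2106.15480, 2021.

\bibitem[Cifarelli and Regazzini(1990)]{CR}
D.~M. Cifarelli and E.~Regazzini. Distribution functions of means of a Dirichlet process. \emph{Ann. Statist.}, 18:429--442, 1990.

\bibitem[Eaton(1981)]{Eaton}
M.~L. Eaton. On the projections of isotropic distributions. \emph{Ann. Statist.}, 9:391--400, 1981.

\bibitem[Gardner et~al.(1999)]{GKS}
R.~J. Gardner, A.~Koldobsky and T.~Schlumprecht. An analytic solution to the Busemann--Petty problem on sections of convex bodies. \emph{Ann. of Math.}, 149:691--703, 1999.

\bibitem[James et~al.(2015)]{JOT}
L.~F. James, P.~Orbanz and Y.~W. Teh. Scaled subordinators and generalizations of the Indian buffet process. arXiv:1510.07309, 2015.

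\bibitem[Kalton et~al.(2007)]{KKYY}
N.~J. Kalton, A.~Koldobsky, V.~Yaskin and M.~Yaskina. The geometry of $L_0$. \emph{Canad. J. Math.}, 59:1029--1049, 2007.

\bibitem[Koldobsky(1991)]{Kol91}
A.~Koldobsky. Schoenberg's problem on positive definite functions. \emph{Algebra i Analiz}, 3, 1991.

\bibitem[Koldobsky(2005)]{Kol05}
A.~Koldobsky. \emph{Fourier Analysis in Convex Geometry}. American Mathematical Society, 2005.

\bibitem[Koldobsky(2011)]{Kol11}
A.~Koldobsky. Positive definite functions and stable random vectors. \emph{Israel J. Math.}, 185:277--292, 2011.

\bibitem[L\'evy(1937)]{Levy}
P.~L\'evy. \emph{Th\'eorie de l'addition des variables al\'eatoires}. Gauthier-Villars, 1937.

\bibitem[Lisitsky(1997)]{Lis}
A.~Lisitsky. The Eaton problem and multiplicative properties of multivariate distributions. \emph{Theory Probab. Appl.}, 42, 1997.

\bibitem[Misiewicz(1988)]{Mis88}
J.~K. Misiewicz. On norm dependent positive definite functions. \emph{Bull. Acad. Sci. Georgian SSR}, 130, 1988.

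\bibitem[Misiewicz(1989)]{Mis89}
J.~K. Misiewicz. Positive definite norm dependent functions on $\ell_\infty$. \emph{Statist. Probab. Lett.}, 8:255--260, 1989.

\bibitem[Misiewicz(1996)]{Mis96}
J.~K. Misiewicz. Substable and pseudo-isotropic processes: connections with the geometry of subspaces of $L_\alpha$-spaces. \emph{Dissertationes Math.}, 358, 1996.

\bibitem[P\'olya(1928)]{Polya}
G.~P\'olya. \"Uber positive Darstellung von Polynomen. \emph{Vierteljahrsschr. Naturforsch. Ges. Z\"urich}, 73:141--145, 1928.

\bibitem[Rubio de Francia(1984)]{Rubio}
J.~L. Rubio de Francia. Factorization theory and $A_p$ weights. \emph{Amer. J. Math.}, 106:533--547, 1984.

\bibitem[Schoenberg(1938)]{Schoenberg}
I.~J. Schoenberg. Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.}, 44:522--536, 1938.

\bibitem[Widder(1941)]{Widder}
D.~V. Widder. \emph{The Laplace Transform}. Princeton University Press, 1941.

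\bibitem[Zastavnyi(1993)]{Zast}
V.~P. Zastavnyi. Positive definite functions depending on the norm. \emph{Russian J. Math. Phys.}, 1, 1993.

\end{thebibliography}

\end{document}
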